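\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\pa}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ov}{\overline}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\cv}{cv}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Finite-time uniqueness by partial data for a two-dimensional
inverse problem with less regular wave speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}
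\maketitle

\begin{abstract}
We study the determination of the wave speed in a planar domain by boundary
measurements of finite duration. We prove that a H\"older continuous speed,
of any positive exponent, is determined by the Dirichlet-to-Neumann map on an
arbitrarily small part of the boundary. A short measurement determines it up
to a depth proportional to the duration. For speeds which are only bounded and
measurable, data on the whole boundary up to time $T$ determine the speed with
an error $O(e^{-\gamma T^2})$ in a negative Sobolev norm.
\end{abstract}

This paper is about the determination of a less regular speed $c$ in the
two-dimensional wave equation, when the measurements are limited both in space
and in time.

At a fixed frequency, the inverse problem for the Schr\"odinger equation in
the plane is now well understood. Following Nachman \cite{Na} and Bukhgeim
\cite{Bu}, Bl{\aa}sten, Imanuvilov and Yamamoto \cite{BIY} proved uniqueness
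for potentials in $L^p$, $p>2$, and logarithmic stability in $W^s_2$. The
range was enlarged to $p>4/3$ by Bl{\aa}sten, Tzou and Wang \cite{BTW}, and to
$p>1$ by C\^arstea and Wang \cite{CW} and by Feizmohammadi \cite{Fe}. For data
on an arbitrary subboundary, see Imanuvilov, Uhlmann and Yamamoto \cite{IUY}.
Bounded potentials are treated with such data by C\^arstea, Feizmohammadi,
Krupchyk and Uhlmann \cite{CFKU}, who build on \cite{OA}. For bounded
measurable conductivities, see Astala and P\"aiv\"arinta \cite{AP} and Harrach
\cite{Ha}. By the Laplace transform, these results determine a rough speed
from an experiment of infinite duration.

For a finite duration, the standard tool is the boundary control method of
Belishev \cite{Be}; see also \cite{BK,KKL}, and \cite{AKKLT,KK} for less
regular and for piecewise smooth metrics. It rests on Tataru's unique
continuation theorem \cite{Ta}. The versions of that theorem which we know
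require at least piecewise Lipschitz speeds, and Pli\'s \cite{Pl} showed that
unique continuation can fail for H\"older principal coefficients even for
elliptic equations in three variables. The results at a fixed frequency do not
apply either. Data up to time $T$ give the Dirichlet-to-Neumann map of the
potential $\tau^2c^{-2}$ only up to an error of about $e^{-T\tau}$. For fixed
$\tau$, a logarithmic estimate turns this error into a power of $1/T$, and for
$\tau\to\infty$ there is no a priori bound on the potential.

Here we analyse these large potentials directly, without unique continuation
for the wave equation. We obtain uniqueness by partial data for H\"older
speeds, and an estimate with a Gaussian rate in $T$ for measurable speeds.

There are six sections. Section 1 formulates the problem, and Section 2 states
the results and describes the method. Sections 3 and 4 contain the tools, and
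the two theorems are proved in Sections 5 and 6.

\section{Formulation}
Let $X\subset\R^2$ be a bounded connected open set with $C^\infty$ boundary.
It may be multiply connected. Let $\Gamma\subset\pa X$ be open and non-empty.
We write $\rho=c^{-2}$, and call $\rho$ \emph{admissible} if it is positive
and $\rho,1/\rho\in L^\infty(X)$. For
$f\in C_0^\infty((0,\infty)\times\Gamma)$ the problem
\[
\rho\,\pa_t^2u-\Delta u=0\ \text{ in }(0,\infty)\times X,\qquad
u|_{\pa X}=f,\qquad u|_{t=0}=\pa_tu|_{t=0}=0
\]
has a unique solution $u^f\in C^\infty([0,\infty);W^2_2(X))$.

\begin{definition}
The Dirichlet-to-Neumann map on $\Gamma$ up to time $T$ is
\[
\Lambda^T_{\rho,\Gamma}f=\pa_\nu u^f|_{(0,T)\times\Gamma}.
\]
\end{definition}

Our question is the following. \emph{Does
$\Lambda^T_{\rho_1,\Gamma}=\Lambda^T_{\rho_2,\Gamma}$, for one finite $T$,
imply $\rho_1=\rho_2$?} By the finite speed of propagation, the data contain
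no information on points whose distance from $\Gamma$ exceeds
$\frac T2\sup c$. Thus $T$ has to be large for uniqueness in all of $X$, and
for small $T$ one can hope at most for uniqueness up to a depth of order $T$.

\medskip
{\bf Notations.} We identify $\R^2$ with $\C$, and write $\pa=\pa_z$,
$\db=\pa_{\bar z}$. The open disc with centre $x$ and radius $r$ is $B(x,r)$,
and $\D=B(0,1)$. The norm of $C^\alpha$ is the sum of the supremum norm and
the H\"older seminorm. We set $\db^{-1}g=\frac1{\pi z}*g$ and
$\Pi=\pa\,\db^{-1}$. The operator $\Pi$ is an isometry of $L^2(\C)$, and its
norm on $L^p(\C)$ is at most $Cp$ for $p\ge2$. The Jacobian of $f$ is
$J(f)=|\pa f|^2-|\db f|^2$. We put $m=\rho/4$, so that
$\Delta v=\tau^2\rho v$ reads $\pa\db v=\tau^2mv$.

\section{Main results}
Our first and principal result is the uniqueness by partial data.

\begin{theorem}\label{T1}
Let $0<\alpha<1$, let $\rho_1,\rho_2$ be admissible, and assume
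$\Lambda^T_{\rho_1,\Gamma}=\Lambda^T_{\rho_2,\Gamma}$.

{\bf A)} There exists $T_0=T_0(X,\Gamma,\alpha)$ such that, if
$\norm{\rho_j}_{C^\alpha(\ov X)}\le M^2$ for $j=1,2$ and $T\ge T_0M$, then
$\rho_1=\rho_2$ in $X$.

{\bf B)} Let $x_0\in\Gamma$ and $\pa X\cap B(x_0,r_0)\subset\Gamma$. There
exist $\gamma=\gamma(\alpha)>0$ and $r_1=r_1(X,x_0,r_0)>0$ such that, if
$\norm{\rho_j}_{C^\alpha(\ov X\cap B(x_0,r_0))}\le M^2$ for $j=1,2$, then
\[
\rho_1=\rho_2\quad\text{in }X\cap B\big(x_0,\min\{r_1,\gamma T/M\}\big).
\]
\end{theorem}

In part B) the time $T>0$ is arbitrary, and no regularity is assumed away from
$x_0$. The linear dependence of the depth on $T$ is the best possible. We do
not obtain the sharp constant, which the boundary control method gives for
smooth speeds.

Our second result needs no regularity at all. We extend $\rho_1-\rho_2$ by
zero outside $X$.

\begin{theorem}\label{T2}
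There exist $C,\gamma>0$, depending only on $X$, with the following property.
If $\rho_1,\rho_2\le M^2$ are admissible and
$\Lambda^T_{\rho_1,\pa X}=\Lambda^T_{\rho_2,\pa X}$, then
\[
\norm{\rho_1-\rho_2}_{W^{-1}_2(\R^2)}
+\big\|\db^{-1}(\rho_1-\rho_2)\big\|_{L^\infty(\R^2)}
\le CM^2e^{-\gamma(T/M)^2}.
\]
\end{theorem}

This is not a uniqueness theorem, and we leave open whether some finite $T$
determines every admissible $\rho$ exactly. By interpolation we obtain an
estimate in the class considered in \cite{BIY}.

\begin{corollary}
If in addition $\norm{\rho_j}_{W^s_2(X)}\le M^2$ with $0<s<\frac12$, then
\[
\norm{\rho_1-\rho_2}_{L^2(X)}\le C(X,s)M^2e^{-\frac{s}{1+s}\gamma(T/M)^2}.
\]
\end{corollary}

The proofs combine the following ideas.
\begin{enumerate}
\item A positive solution reduces $\pa\db v=\tau^2mv$ to an equation of Vekua
type with a coefficient of size $\tau$. Kenig, Silvestre and Wang \cite{KSW}
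used this reduction for Landis' conjecture. In one dimension, exponentially
close data at large negative energies appear in the local Borg--Marchenko
theorem of Simon \cite{Si}.
\item We use solutions which behave like $e^{kz}$, their $\db$-equation in
$k$, and the argument principle in $k$, as in \cite{Na,AP}. With
$k=\tau\kappa$, the data control this equation only on a bounded disc of
values $\kappa$. On this disc we prove a maximum principle for the limiting
phases, which solve $\pa\phi\,\db\phi=m$. For smooth coefficients this eikonal
equation is studied in \cite{AKMM}.
\item For partial data we place the singularity of the solutions next to the
point under study, and treat the distant part of the medium as a hole. Holes
are used in the static problem in \cite{Ha}. The hole destroys the holomorphy
of the phases in $\kappa$. We recover it by Legendre transforms, defined
through critical values of quasiregular maps, and then continue analytically
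to $\kappa=\infty$. This is the main step of the paper.
\end{enumerate}

\section{Key lemmas and definitions}
We first pass to imaginary frequencies. Let $\Lambda_j(\tau)$ be the
Dirichlet-to-Neumann map of $\Delta-\tau^2\rho_j$ in $X$. If $v_j$ is the
solution for $\rho_j$ with trace $h_j$, then Green's formula gives
\begin{equation}\label{aless}
\langle(\Lambda_1(\tau)-\Lambda_2(\tau))h_1,h_2\rangle
=\tau^2\int_X(\rho_1-\rho_2)v_1v_2\,dx .
\end{equation}

\begin{lemma}\label{laplace}
Let $\Lambda^T_{\rho_1,\Gamma}=\Lambda^T_{\rho_2,\Gamma}$ and $0<T'<T$. Then,
for $\tau\ge1$ and $h_1,h_2$ with compact support in $\Gamma$, the modulus of
\eqref{aless} is at most
$Ce^{-T'\tau}\norm{h_1}_{W^{1/2}_2}\norm{h_2}_{W^{1/2}_2}$, where $C$ is
independent of $\tau,h_1,h_2$.
\end{lemma}
\begin{proof}
We may take $h_1,h_2$ smooth. Let $E$ be the harmonic extension, and let
$f=\vartheta(t)h_1$, where $0\le\vartheta\in C_0^\infty(0,T-T')$ has integral
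one. The energy estimate for $u^f-\vartheta Eh_1$ and its time derivatives
shows that
\[
\langle\pa_\nu u^f,h_2\rangle
=\int_X(\nabla u^f\cdot\nabla Eh_2+\rho_j\,\pa_t^2u^f\,Eh_2)\,dx
\]
is bounded by $C\norm{h_1}\norm{h_2}$ for all $t$. The difference of these
functions for $j=1,2$ vanishes for $t<T$. Its Laplace transform is
\eqref{aless} multiplied by
$\int e^{-\tau t}\vartheta\,dt\ge e^{-(T-T')\tau}$.
\end{proof}

A continuous $f\in W^1_{2,loc}$ is called \emph{$\delta$-quasiregular},
$0\le\delta<1$, if $|\db f|\le\delta|\pa f|$ almost everywhere. We use the
following classical facts, see \cite{AIM,Ve}.

Such a map is a holomorphic function of a quasiconformal homeomorphism. Hence
the identity theorem, the maximum principle and the argument principle hold
for it, and its branch points are defined. For fixed $\delta$ the class is
closed under locally uniform limits. A family in this class is normal if it is
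bounded at one point and has locally bounded real parts. The homeomorphism and
its inverse are locally H\"older continuous with exponent
$\frac{1-\delta}{1+\delta}$. Therefore, if $\delta\le\frac1{10}$ and $f$ is
not constant, then
\begin{equation}\label{branch}
z_0\text{ is a branch point of }f\iff f(z)-f(z_0)=O(|z-z_0|^{3/2}).
\end{equation}

The \emph{similarity principle} is the following statement. Let
$H\in W^1_4(D)$ satisfy $|\db H|\le\delta|\pa H|+r|H|$ in a bounded domain
$D$, where $\delta\norm{\Pi}_{L^4\to L^4}\le\frac12$. Then $H=e^sH_0$, where
$H_0$ is $\delta$-quasiregular and
$\norm s_{L^\infty}\le C(D)\norm r_{L^4}$. If $\delta=0$, one can take
$s=\db^{-1}(\db H/H)$, and this applies also on $\C$ when $r$ has compact
support.

\begin{lemma}\label{positive}
Let $0\le m\le M^2$ be measurable in an open set $D$, and let $w_\tau>0$ solve
$\pa\db w_\tau=\tau^2mw_\tau$ in $D$. Put $a_\tau=\tau^{-1}\db\log w_\tau$.
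There is an absolute constant $C_0$ such that, on every compact subset of $D$,
\begin{equation}\label{atau}
|a_\tau|\le\tfrac12C_0M\ \text{ for large }\tau,\qquad
|a_\tau|^2\to m,\quad\tau^{-1}\nabla a_\tau\to0\ \text{ in }L^4 .
\end{equation}
\end{lemma}
\begin{proof}
The bound follows from Harnack's inequality and the gradient estimate on discs
of radius $1/(M\tau)$. We have
\begin{equation}\label{riccati}
\tau^{-1}\pa a_\tau=m-|a_\tau|^2,
\end{equation}
so that $|a_\tau|^2\to m$ in the sense of distributions.

Let $z_0$ be a Lebesgue point of $m$. The functions
$w_\tau(z_0+z/\tau)/w_\tau(z_0)$ are precompact in $C^1_{loc}(\C)$, and each
limit $w$ is a positive solution of $\Delta w=4m(z_0)w$ in $\C$. Let
$p=\sup(\pa_{x_1}w/w)<\infty$. For a limit $\tilde w$ of normalized translates
of $w$ this supremum is attained, and the strong maximum principle gives
$\tilde w=e^{px_1}g(x_2)$. Since $g>0$ and $g''=(4m(z_0)-p^2)g$, we get
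$p^2\le4m(z_0)$. The same holds in every direction. Thus
$\limsup|a_\tau|^2\le m$ almost everywhere.

Together with the weak convergence and the bound, this gives
$|a_\tau|^2\to m$ in $L^4_{loc}$. The last assertion follows from
\eqref{riccati} and the interior $L^4$ estimate for $\pa$.
\end{proof}

\begin{lemma}\label{eik}
Let $0\le m\le M^2$, let $a_\tau$ be any functions satisfying \eqref{atau},
and let $F_\tau\in W^1_{4,loc}(D)$ solve $\db F_\tau=\tau a_\tau\ov{F_\tau}$.

{\bf A)} Let $b$ be continuous in $D$ and $|b|\ge2C_0M$. On any relatively
compact open subset, for large $\tau$, there is $H_\tau\in W^1_4$ with
$|F_\tau-H_\tau|\le\frac12|H_\tau|$ and
\begin{equation}\label{H}
\Big|\db H_\tau-\tau\frac mbH_\tau\Big|
\le\frac{C_0M}{|b|}\,|\pa H_\tau-\tau bH_\tau|+\tau r_\tau|H_\tau| .
\end{equation}
Here $r_\tau$ does not depend on $F_\tau$, and $r_\tau\to0$ in $L^4$.

{\bf B)} Let $F_\tau=e^{\tau\phi_\tau}$, where $\phi_\tau$ is continuous and
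$\phi_\tau\to\phi$ locally uniformly. Then $\phi\in W^1_{4,loc}(D)$, and
almost everywhere $|\db\phi|\le C_0M$ and
\begin{equation}\label{incl}
\Big|\db\phi-\frac mb\Big|\le\frac{C_0M}{|b|}\,|\pa\phi-b|
\quad\text{for all }b\in\C,\ |b|\ge2C_0M .
\end{equation}
In particular $\pa\phi\,\db\phi=m$ almost everywhere in
$\{|\pa\phi|\ge2C_0M\}$.
\end{lemma}
\begin{proof}
A) Choose smooth $b_\tau$ with $b_\tau\to b$ and $\tau^{-1}\nabla b_\tau\to0$
locally uniformly. Put $\beta=a_\tau/\ov{b_\tau}$, so that
$|\beta|\le C_0M/|b|\le\frac12$, and define $H_\tau$ by
$F_\tau=H_\tau+\beta\ov{H_\tau}$. The equation becomes
\[
\db H_\tau-\tau\frac{|a_\tau|^2}{b_\tau}H_\tau
=-\beta\,\ov{(\pa H_\tau-\tau b_\tau H_\tau)}-(\db\beta)\ov{H_\tau},
\]
and \eqref{H} follows from \eqref{atau}.

B) Since $|\db\phi_\tau|=|a_\tau|$, the sequence $\phi_\tau$ is bounded in
$W^1_{4,loc}$ and $|\db\phi|\le C_0M$. Apply A) with a constant $b$. Then
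$g_\tau=\phi_\tau+\tau^{-1}\log(H_\tau/F_\tau)$ is also bounded in
$W^1_{4,loc}$ and tends to $\phi$. With $\delta=C_0M/|b|$, put
\[
I(g)=|\db g-m/b|^2-\delta^2|\pa g-b|^2 .
\]
By \eqref{H}, $\limsup\int\zeta I(g_\tau)\le0$ for every test function
$\zeta\ge0$. Up to terms which are affine in $\nabla g$, $I(g)$ equals
$(1-\delta^2)|\db g|^2-\delta^2J(g)$. The first term is convex and the
Jacobian is weakly continuous. Hence $I(\phi)\le0$ almost everywhere. It
remains to let $b$ run through a countable dense set.
\end{proof}

For two solutions of the eikonal equation with the same $m$ we have
\begin{equation}\label{diff}
\db(\phi-\chi)=-\frac{m}{\pa\phi\,\pa\chi}\,\pa(\phi-\chi).
\end{equation}
So their difference is quasiregular if $\pa\phi$ and $\pa\chi$ are large.
H\"older continuity enters our proof mainly through the next lemma.

\begin{lemma}\label{families}
Let $D$ be a disc and $m,g\in C^\alpha(\ov D)$. There is $C$, depending on
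$\alpha$, the radius of $D$ and the norms of $m,g$, such that for
$|\lambda|\ge C$ the equation
\[
\db\sigma=\frac{mg}{1+\lambda^{-2}g\,\pa\sigma}
\]
has a solution with $\norm\sigma_{C^{1,\alpha}(\ov D)}\le C$. One may require
either that $\sigma$ is holomorphic in $\lambda$, or that $\re\sigma=0$ on
$\pa D$. Wherever $g=1/h'$ with $h$ holomorphic, the function
$S=\lambda h+\lambda^{-1}\sigma$ satisfies $\pa S\,\db S=m$.
\end{lemma}
\begin{proof}
An extension operator followed by $\db^{-1}$ is a bounded right inverse
$C^\alpha(\ov D)\to C^{1,\alpha}(\ov D)$ of $\db$, see \cite{Ve}. Subtracting
a Schwarz integral, we get a bounded real linear right inverse whose values
have zero real part on $\pa D$. With either of them the equation is solved by
the contraction principle. With the first, the iterates are holomorphic in
$\lambda$.
\end{proof}

We now define critical values of maps which need not be differentiable.

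\begin{lemma}\label{crit}
Let $h$ be holomorphic in a disc with centre $z_0$, and let $h'(z_0)=0$,
$h''(z_0)\ne0$. There is a neighbourhood $V_0$ of $z_0$ such that every
quasiregular $f$ which is uniformly close enough to $h$ has exactly one branch
point $z_f$ in $V_0$. This point depends continuously on $f$. The number
$\cv f:=f(z_f)$ satisfies $|\cv f-h(z_0)|\le\sup|f-h|$. For each neighbourhood
$V$ of $z_f$ we have
\begin{equation}\label{cvlip}
|\cv\tilde f-\cv f|\le\sup_V|\tilde f-f|
\end{equation}
for all quasiregular $\tilde f$ which are sufficiently close to $f$.
\end{lemma}
\begin{proof}
Suppose that $f=p+\xi^2$ on $\{|\xi|\le r\}$, where $\xi$ is an orientation
preserving topological coordinate. Let $\tilde f$ be quasiregular and
$|\tilde f-f|\le\delta<r^2/8$ on this set. We claim that $\tilde f$ has
exactly one branch point in $\{|\xi|<r/2\}$, and that $|\tilde f-p|\le\delta$
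and $|\xi|^2\le2\delta$ at this point.

The preimage of $B(p,r^2/2)$ under $\tilde f$ contains $\{|\xi|<r/2\}$, and is
mapped properly with degree two. Its components are simply connected by the
maximum principle. By the Riemann--Hurwitz formula it contains at most one
branch point. Suppose that there is no branch value in $\ov{B(p,\delta')}$,
where $\delta<\delta'<r^2/2$. Then $\tilde f$ has a continuous right inverse
$y\mapsto\xi(y)$ on this disc. On its boundary
$|\xi(y)^2-(y-p)|\le\delta<|y-p|$. So $\xi(y)^2$ has winding number one, which
is impossible for a square. This proves the claim.

We apply the claim first with $(h,f)$ in place of $(f,\tilde f)$. Then we
apply it to $(f,\tilde f)$ in a coordinate disc around $z_f$ contained in $V$.
\end{proof}

Subtracting a constant from $\tilde f$ in \eqref{cvlip} and shrinking $V$, we
obtain a rule of differentiation:
\begin{equation}\label{env}
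\frac{f_t-f_0}t\to g\ \text{ uniformly}\quad\Longrightarrow\quad
\frac{\cv f_t-\cv f_0}t\to g(z_{f_0})\qquad(t\to0).
\end{equation}
If $f$ and $g$ are holomorphic and $g$ is small, Taylor's formula gives
\begin{equation}\label{second}
\cv(f+g)=\cv f+g(z_f)+O(\sup|g|^2).
\end{equation}

\section{Preliminary estimates}
Let $w>0$ be a Lipschitz function on $\C$ with $w=1$ outside $\D$. The
constants in Propositions \ref{cgo} and \ref{compare} are absolute. Their
independence of $w$ is what allows an arbitrary hole. We consider the real
linear equation
\begin{equation}\label{vekua}
\db F=(\db\log w)\,\ov F .
\end{equation}
For real $u,v$, the function $F=wu+iv/w$ solves it if and only if
$w^2\db u+i\db v=0$. This means that $\operatorname{div}(w^2\nabla u)=0$ and
that $v$ is a conjugate function of $u$.

For $k\in\C$ and a polynomial $p$, there is a unique solution of the form
$e^{kz}(p(z)+O(1/z))$, and it is smooth in $k$. Indeed, by the similarity
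principle and Liouville's theorem, such a solution equals $e^{kz+s}p_1$, where
$s=O(1/z)$ and $p_1$ is a polynomial with the same leading term as $p$. This
gives uniqueness. Existence and smoothness follow from the Fredholm
alternative for the integral equation
$\mu=p+\db^{-1}(e^{\ov{kz}-kz}\,\ov\mu\;\db\log w)$ in $C(\ov\D)$.

Let $F^\omega(z,k)$ be the solution for a constant $p=\omega$. It has no zeros
if $\omega\neq0$, and it is real linear in $\omega$. Hence
\begin{equation}\label{Qn}
F^\omega=e^{kz}Q\,(\omega+n\ov\omega),\qquad Q\ne0,\quad|n|<1 .
\end{equation}
For $|z|>1$ the functions $Q$ and $n$ are holomorphic, with $Q(\infty)=1$ and
$n(\infty)=0$. By the Schwarz lemma $|n|\le1/|z|$ there, and
$n=\ov{t(k)}/z+O(z^{-2})$ with $|t(k)|\le1$. If $F$ solves \eqref{vekua} in an
open set, and $\beta(z)$ is defined by $F(z)=F^{\beta(z)}(z,k)$, then
differentiation gives
\begin{equation}\label{beta}
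\db\beta=-n\,\ov{\pa\beta}.
\end{equation}
We define $U^\xi(z,k)$ by $\re(\ov\xi F^\omega)=\re(\omega U^\xi)$ for all
$\omega,\xi\in\C$. The real linear maps $\omega\mapsto F^\omega$ and
$\xi\mapsto U^\xi$ have the same singular values. The equation in the next
proposition is that of \cite{AP}.

\begin{proposition}\label{cgo}
We have $\pa_{\bar k}U^\xi=t(k)\ov{U^\xi}$. Moreover
$|\nabla_kU^\xi|\le C_1|U^\xi|$ for $|z|\le1$.
\end{proposition}
\begin{proof}
Let $k=k_1+ik_2$. Comparing the polynomial parts at infinity, we find
$\pa_{k_1}F^\omega+\pa_{k_2}F^{i\omega}=2F^{\ov{t\omega}}$. This is the stated
equation.

Let $|\omega|=|\theta|=1$, and let $\pa_\theta$ be the derivative in $k$ in
the direction $\theta$. Define $\beta$ by
$\pa_\theta F^\omega=F^{\beta(z)}$. Then
$\re(\omega\,\pa_\theta U^\xi)=\re(\beta U^\xi)$, so it suffices to bound
$\beta_0=\beta(z_0)$ for $|z_0|\le1$. For every constant $y$, the solution
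$\pa_\theta F^\omega-F^y$ has a polynomial part of degree one, and hence
exactly one zero. Thus $\beta$ is a homeomorphism of $\C$. Put
$\tilde\beta=\beta-\beta_0$. For $|z|>1$ the function
\[
h=\tilde\beta+n\ov{\tilde\beta}
=\frac{\pa_\theta F^\omega-F^{\beta_0}}{e^{kz}Q}
=\theta\omega z+\theta\,\ov{t\omega}-\beta_0+O(1/z)
\]
is holomorphic and has no zeros.

Let $[y_1,y_2]$ be the range of $\log|\tilde\beta|$ on $|z|=4$. For $y$ in
this interval, the level set $\{\log|\tilde\beta|=y\}$ is a Jordan curve
around $z_0$ which meets $|z|=4$. So its length in $3<|z|<5$ is at least one.
Let $V$ be the part of this annulus where
$y_1\le\log|\tilde\beta|\le y_2$. By the coarea formula and \eqref{beta},
\[
y_2-y_1\le\int_V\big|\nabla\log|\tilde\beta|\big|
\le C\Big(\int_V\frac{J(\tilde\beta)}{|\tilde\beta|^2}\Big)^{1/2}
\le C(y_2-y_1)^{1/2}.
\]
Hence the oscillation of $\log|h|$ on $|z|=4$ is bounded. The mean of
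$\log|h/z|$ on this circle is zero, so that $|h|\le C$ there. The mean of $h$
is $\theta\,\ov{t\omega}-\beta_0$, and we conclude $|\beta_0|\le C$.
\end{proof}

Since $F^\omega(z,0)=w\re\omega+iw^{-1}\im\omega$, it follows that
\begin{equation}\label{size}
\big|\log|F^\omega(z,k)|\big|\le C_1|k|+|\log w(z)|
\qquad(|z|\le1,\ |\omega|=1).
\end{equation}
Using this on $|z|=1$ and the maximum principle, we also get
$|\log|Q||\le C(1+|k|)$ for $|z|\ge1$.

\begin{proposition}\label{compare}
Let $w_1,w_2$ be as above, and let $\mathcal N_j$ be the Dirichlet-to-Neumann
map of the conductivity $w_j^2$ in $\D$. If
$\norm{\mathcal N_1-\mathcal N_2}_{W^{1/2}_2\to W^{-1/2}_2}\le\delta\le1$,
then for $|\omega|=1$
\[
|t_1(k)-t_2(k)|+\sup_{|z|\ge3}|e^{-kz}(F_1^\omega-F_2^\omega)|
\le C\delta^{1/2}e^{C|k|}.
\]
\end{proposition}
\begin{proof}
Put $u=\re F_1^\omega/w_1$. By Caccioppoli's inequality with a cut-off equal
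to one on $B(0,2)$, the norm of $u$ in $W^{1/2}_2(\pa\D)$ is at most
$Ce^{C|k|}$. Let $\tilde u$ solve
$\operatorname{div}(w_2^2\nabla\tilde u)=0$ in $B(0,3)$, with $\tilde u=u$ on
$|z|=3$. Then $y=\tilde u-u$ satisfies
\[
\int_{1<|z|<3}|\nabla y|^2+\langle\mathcal N_2y,y\rangle
=\langle(\mathcal N_1-\mathcal N_2)u,y\rangle .
\]
So $y$ is $O(\delta e^{C|k|})$ in $W^1_2(1<|z|<3)$, where it is harmonic.
Choosing the constant in the conjugate function of $\tilde u$, we get a
solution $\tilde F$ of \eqref{vekua} for $w_2$ in $B(0,3)$ such that
$\tilde F-F_1^\omega=O(\delta e^{C|k|})$ in $C^1$ on $|z|=2$.

Define $\beta_-$ for $|z|\le2$ by $\tilde F=F_2^{\beta_-}$, and $\beta_+$ for
$|z|\ge2$ by $F_1^\omega=F_2^{\beta_+}$. By \eqref{beta} we have
$J(\beta_-)\ge0$ and $|\nabla\beta_+|^2\le CJ(\beta_+)$. Also
$\nabla\beta_+=O(|z|^{-2})$ at infinity. Stokes' formula gives
\[
\int_{|z|<2}J(\beta_-)+\int_{|z|>2}J(\beta_+)
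=\frac1{2i}\oint_{|z|=2}(\ov{\beta_-}\,d\beta_--\ov{\beta_+}\,d\beta_+)
\le C\delta e^{C|k|}.
\]
Hence, on $2<|z|<3$, the function $\beta_+-\omega$ differs from a constant by
$O(\delta^{1/2}e^{C|k|})$ in $L^2$. The holomorphic functions $n_2$ and
\[
\frac{F_1^\omega-F_2^\omega}{e^{kz}Q_2}
=(\beta_+-\omega)+n_2\,\ov{(\beta_+-\omega)}
\]
vanish at infinity, so they have mean zero on this annulus. Therefore the
constant obeys the same bound, and so does the last function. The maximum
principle and Cauchy's formula finish the proof.
\end{proof}

Both theorems will be reduced to the following situation.

\begin{definition}
Let $0\le\ep<\frac1{100}$ and $M,L>0$. Let $m_1,m_2$ be measurable functions
on $\{|z|\ge\ep\}$, with $0\le m_j\le M^2$ and $m_j=0$ for $|z|\ge\frac12$. We
say that $(m_1,m_2)$ satisfies \emph{condition $A(\ep,M,L)$} if, for a
sequence $\tau\to\infty$, there are bounded $q_{j,\tau}\ge0$ on $\D$, equal to
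$\tau^2m_j$ for $|z|>\ep$, such that the Dirichlet-to-Neumann maps $N_j$ of
$\pa\db-q_{j,\tau}$ in $\D$ satisfy
\[
\norm{N_1-N_2}_{W^{1/2}_2\to W^{-1/2}_2}\le e^{-L\tau}.
\]
\end{definition}

No uniform bound is imposed on $q_{j,\tau}$ in the hole $|z|\le\ep$. Assume
this condition. Let $w_j$ solve $\pa\db w_j=q_{j,\tau}w_j$ in $\D$ with
boundary value one, and extend it by one. Then $0<w_j\le1$, and $w_j$ is
harmonic for $\frac12<|z|<1$. So $\nabla\log w_j$ is bounded near $\pa\D$, and
$N_j1$ is bounded in $W^{3/2}_2(\pa\D)$, uniformly in $\tau$. By
interpolation, $(N_1-N_2)1=O(e^{-L\tau/2})$ in $W^{1/2}_2(\pa\D)$. Since
$\mathcal N_jh=N_jh-hN_j1$, Proposition \ref{compare} applies with
\begin{equation}\label{delta}
\delta=Ce^{-L\tau/2}.
\end{equation}

Fix $\kappa\in\C$, let $|\omega_\tau|=1$, and put
$\phi_\tau=\tau^{-1}\log F_j^{\omega_\tau}(\cdot,\tau\kappa)$. We take the
branch for which $\phi_\tau-\kappa z$ is $O(1/\tau)$ at infinity. By Lemma
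\ref{positive}, for $|z|\ge2\ep$ and large $\tau$ we have
$|\db\phi_\tau|\le C_0M$ and $|\log w_j|\le CM\tau$. The function
\[
\phi_\tau-\kappa z-\db^{-1}(1_{\{|z|>2\ep\}}\db\phi_\tau)
\]
is holomorphic for $|z|>2\ep$. By \eqref{size}, its real part is
$O(|\kappa|+M)$. By the Schwarz lemma it is
$O(\ep(|\kappa|+M)/|z|+1/\tau)$ for $|z|\ge4\ep$. Therefore $\phi_\tau$ has
subsequences which converge locally uniformly in $|z|>4\ep$, and in all of
$\C$ if $\ep=0$. We call their limits \emph{limit phases} for $(m_j,\kappa)$.
A limit phase satisfies the conclusions of Lemma \ref{eik} B), and
\begin{equation}\label{C0}
|\phi-\kappa z|\le C\ep|\kappa|/|z|+CM .
\end{equation}
Moreover $\phi-\kappa z$ is holomorphic for $|z|>1$ and vanishes at infinity.

For $4\ep<|z|\le1$ we set
\begin{align*}
\psi_j^+(z,\kappa)&=\limsup_{\tau\to\infty}\,\tau^{-1}
\log\max_{|\omega|=1}|F_j^\omega(z,\tau\kappa)|,\\
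\psi_j^-(z,\kappa)&=\liminf_{\tau\to\infty}\,\tau^{-1}
\log\min_{|\omega|=1}|F_j^\omega(z,\tau\kappa)| .
\end{align*}
Each of these numbers is the real part of a limit phase at $z$. By Proposition
\ref{cgo}, the functions under the limits are $C_1$-Lipschitz in $\kappa$. The
following maximum principle is where the data are used.

\begin{proposition}\label{maxp}
There is an absolute constant $C_2$ such that, under condition $A(\ep,M,L)$,
for $|\kappa_0|\le R\le L/C_2$ we have
\[
(\psi_1^--\psi_2^+)(z,\kappa_0)\le
\max_{|\kappa|=R}(\psi_1^+-\psi_2^-)(z,\kappa).
\]
The same holds with the indices exchanged. Moreover
$F_1^1(z,\tau\kappa_0)/F_2^1(z,\tau\kappa_0)\to1$ uniformly in $|z|\ge3$.
\end{proposition}
\begin{proof}
The last assertion follows from Proposition \ref{compare}, \eqref{delta} and
the bound for $\log|Q|$.

Fix $z$ and put $k_0=\tau\kappa_0$. Choose $|\xi|=1$ and $p>0$ such that
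$W=U_1^\xi/(pU_2^1)$ equals one at $k_0$. Then
$\liminf\tau^{-1}\log p\ge(\psi_1^--\psi_2^+)(z,\kappa_0)$. If the inequality
fails, then $|W|\le\frac12$ on $|k|=R\tau$ for large $\tau$. By Proposition
\ref{cgo}, on the disc $|k|\le R\tau$ we have $|W|\le e^{2C_1R\tau}$ and
\[
|\pa_{\bar k}W|=|t_1\ov W-t_2W|\le2|1-W|+|t_1-t_2|\,|W| .
\]
So $\pa_{\bar k}(1-W)=g(1-W)+r$, with $|g|\le2$ and
$|r|\le Ce^{(CR-L/4)\tau}$. Extend $g$ and $r$ by zero, and put
$s=\db^{-1}g$. Then $|s|\le CR\tau$, and
\[
h=e^{-s}(1-W)-\db^{-1}(e^{-s}r)
\]
is holomorphic in the disc. If $C_2$ is large, the last term has modulus less
than $\frac18\min|e^{-s}|$ for large $\tau$. On the boundary circle $h$ then
has winding number zero, and $|h|\ge\frac38\min|e^{-s}|$. So $h$ has no zeros,
and this lower bound holds in the whole disc. This contradicts $W(k_0)=1$.
\end{proof}

For H\"older coefficients the limit phases form a regular family.

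\begin{proposition}\label{phases}
For every $\eta>0$ there is $\ep>0$ with the following property. Let
$\norm{m_j}_{C^\alpha(|z|\ge\ep)}\le M^2$, let $R\ge R_0(\eta,\alpha,M)$, and
assume condition $A(\ep,M,C_2R^2)$. Then there are continuous functions
$\phi_j(z,\kappa)$, defined for $|z|>\frac1{20}$ and $|\kappa|\ge R$, such
that:
\begin{enumerate}
\item[(i)] $\phi_j-\kappa z$ has modulus at most $\eta|\kappa|$, and is
$\eta$-Lipschitz in $\kappa$;
\item[(ii)] $\phi_j(\cdot,\kappa)\in W^1_{2,loc}$, and almost everywhere
$\pa\phi_j\,\db\phi_j=m_j$ and $|\pa\phi_j|\ge|\kappa|/4$;
\item[(iii)] if $m_1=m_2$ for $|z|>\frac19$, then $\phi_1=\phi_2$ for
$|z|>\frac19$ and $|\kappa|\le R^2$;
\item[(iv)] for $|z|\le1$ and $R\le|\kappa_0|\le R'\le R^2$,
\[
|\re(\phi_1-\phi_2)(z,\kappa_0)|\le
\max_{|\kappa|=R'}|\re(\phi_1-\phi_2)(z,\kappa)| .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\Omega=\{|z|>\ep^{1/4}\}$. We take $\ep$ small and then $R$ large.

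We first show that every limit phase $\phi$ with $|\kappa|\ge R$ satisfies
(ii) in $\Omega$. Let $D$ be a disc with centre in $\Omega$ and radius
$d=\ep^{1/4}/2$, and let $D'$ be the concentric disc of radius $d/2$. By
\eqref{C0}, $|\phi-\kappa z|\le|\kappa|d/100$ on $D$. Let $S(z,\lambda)$ be
given on $D$ by Lemma \ref{families}, with $h=z$ and
$|\kappa|/8\le|\lambda|\le|\kappa|/2$. By \eqref{incl} with $b=\pa S$, the map
$\phi-S$ is quasiregular. It differs from $(\kappa-\lambda)z$ by at most
$|\kappa|d/50$. By the argument principle it is injective on $D'$.

For $z\ne z'$ in $D'$, the function
\[
\lambda\mapsto\frac{S(z,\lambda)-S(z',\lambda)}{z-z'}=\lambda+O(1/|\lambda|)
\]
takes every value of modulus $|\kappa|/4$. Therefore
$|\phi(z)-\phi(z')|/|z-z'|$ is never equal to $|\kappa|/4$. It is larger than
this when $|z-z'|=d/2$, and the set of pairs $z\ne z'$ is connected. Hence it
is always larger. This gives $|\pa\phi|\ge|\kappa|/4$ almost everywhere, and
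Lemma \ref{eik} B) gives the eikonal equation.

We pass to a subsequence along which
$\tau^{-1}\log F_j^1(\cdot,\tau\kappa)$ converges for all $\kappa$ in a
countable dense subset of $\{|\kappa|\ge R\}$. Denote the limit by
$\phi_j(\cdot,\kappa)$. By \eqref{Qn}, any other limit phase for
$(m_j,\kappa)$ agrees with it for $|z|>1$. By \eqref{diff} and the identity
theorem, they agree in $\Omega$. Thus $\psi_j^\pm=\re\phi_j$ in
$\Omega\cap\ov\D$. In the same way, (iii) follows for these $\kappa$ from the
last assertion of Proposition \ref{maxp}.

For two such values put
$g=(\phi_j(\cdot,\kappa)-\phi_j(\cdot,\kappa'))/|\kappa-\kappa'|$ and
$\theta=(\kappa-\kappa')/|\kappa-\kappa'|$. By \eqref{diff}, $g$ is
$16M^2R^{-2}$-quasiregular in $\Omega$. The function $g-\theta z$ is
holomorphic for $|z|>1$ and vanishes at infinity. Since $\psi_j^\pm$ is
$C_1$-Lipschitz, $|\re(g-\theta z)|\le C_1+1$ in $\Omega\cap\ov\D$, and hence
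in $\Omega$. The functions with these properties form a normal family, and
their limits as $R\to\infty$ are holomorphic. For such a limit the Schwarz
lemma gives $|g-\theta z|\le C\ep^{1/4}$ for $|z|\ge\frac1{20}$. Together with
\eqref{C0} this proves (i) on the dense set.

By (i), $\phi_j$ extends continuously to all $|\kappa|\ge R$. By
Caccioppoli's inequality for $g$, the extension is continuous with values in
$W^1_{2,loc}$. So (i)--(iii) persist, and (iv) is Proposition \ref{maxp}.
\end{proof}

The last estimate of this section is a form of Hopf's lemma. The point is that
the rate of decay is linear in $d$, with a large slope.

\begin{proposition}\label{hopf}
Let $m\ge0$ and $\norm m_{C^\alpha(\ov\D)}\le1$. Let $s\ge s_0(\alpha)$ and
$0<d\le\frac12$. For all large $\tau$, every real solution of
$\pa\db u=\tau^2mu$ in $\D$ satisfies
\[
\norm u_{L^2(B(0,1-d))}\le e^{4s\tau}\norm u_{L^2(B(0,1/2))}
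+e^{-sd\tau/2}\norm u_{L^2(\D)} .
\]
\end{proposition}
\begin{proof}
Lemma \ref{families} with $g=z$ gives a solution $\chi=s\log z+\sigma/s$ of
the eikonal equation, with $\re\chi=0$ on $\pa\D$. For large $s$ and
$|z|\ge\frac14$ we have $|\pa\chi|\ge s/2$ and
\[
-4s(1-|z|)\le\re\chi\le-\tfrac34s(1-|z|).
\]
Take a positive solution $w_\tau$ in $\D$, and $a_\tau$ as in Lemma
\ref{positive}. By \eqref{riccati}, the function $F=\pa u-\tau\ov{a_\tau}u$
solves $\db F=-\tau\ov{a_\tau}\,\ov F$. We apply Lemma \ref{eik} A), with the
coefficient $-\ov{a_\tau}$ and $b=\pa\chi$, on the annulus
$\frac14\le|z|\le1-\frac d{100}$. The function
$H=H_\tau z^{-\lfloor s\tau\rfloor}e^{-\tau\sigma/s}$ satisfies
\[
|\db H|\le Cs^{-1}|\pa H|+(\tau r_\tau+C)|H| .
\]
By the similarity principle, $|H|$ is at most $e^{o(\tau)}$ times its maximum
on the two boundary circles, uniformly in $u$. On these circles we bound $F$
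by interior elliptic estimates. This gives, on the annulus,
\[
|F(z)|\le e^{o(\tau)-\frac34s\tau(1-|z|)}
\big(e^{3s\tau}\norm u_{L^2(B(0,1/2))}+e^{sd\tau/25}\norm u_{L^2(\D)}\big).
\]
Finally $|\nabla u|\le2|F|+C_0\tau|u|$. We take $s\ge2C_0$, and apply
Gronwall's inequality along the radii from $|z|=\frac14$.
\end{proof}

\section{Proof of Theorem \ref{T1}}
The heart of the proof is the following local result.

\begin{proposition}\label{local}
There is an absolute constant $\ep>0$, and for all $\alpha,M$ there is $L>0$,
with the following property. Let $\norm{m_j}_{C^\alpha(|z|\ge\ep)}\le M^2$, and
assume condition $A(\ep,M,L)$. If $m_1=m_2$ for $|z|>\frac19$, then $m_1=m_2$
for $|z|\ge\frac1{10}$.
\end{proposition}
\begin{proof}
We apply Proposition \ref{phases} with a small absolute constant $\eta$ and a
large $R$, and put $L=C_2R^2$. Fix $z_0$ with
$\frac1{10}\le|z_0|\le\frac19$. We replace $m_j(z)$ by $m_j(z_0+z)$ and
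$\phi_j(z,\kappa)$ by $\phi_j(z_0+z,\kappa)-\kappa z_0$, and work in $B(0,d)$
with $d=\frac1{20}$. Throughout, $R\le|\kappa|\le R^2$. The disc $B(0,d/4)$
contains a disc $Z$ of radius $\frac1{2000}$ on which $m_1=m_2$ and
$\phi_1=\phi_2$.

By Lemma \ref{families}, there are solutions $S_j$ of the eikonal equation for
$m_j$, holomorphic in their parameters for $|\lambda|,|\mu|\ge R/2$, with
\[
S_1(z,\lambda)=\lambda e^z+O(1/|\lambda|),\qquad
S_2(z,\mu)=-\mu e^{-z}+O(1/|\mu|)\qquad\text{in }C^1 .
\]

Below, $o(1)$ denotes a quantity which tends to zero with $\eta$, provided
that $R$ is large enough in terms of $\eta,\alpha,M$. The parameters
$\kappa,\lambda,\mu$ always have comparable moduli, and $f\approx g$ means
that $|f-g|$ is $o(1)$ times this modulus. Each function whose critical value
we take is $\approx$ an explicit holomorphic function with a non-degenerate
critical point. After scaling, these models form a compact family, so that
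Lemma \ref{crit} and \eqref{second} apply uniformly. We also use the following
consequence of Brouwer's degree. A continuous map of a disc which is
$o(1)$-close to a fixed conformal map covers any given compact subset of the
image of that map. We refer to this as \emph{surjectivity}.

\medskip
\emph{First step: Legendre transforms.} By \eqref{diff}, $\phi_j-S_j$ is
$o(1)$-quasiregular. For $|\log(\kappa/\lambda)|<0.9d$ and
$|\log(\mu/\kappa)|<0.9d$ we define
\begin{align*}
A_1(\lambda,\kappa)&=\cv_z\big(\phi_1(z,\kappa)-S_1(z,\lambda)\big)
\approx\kappa\big(\log(\kappa/\lambda)-1\big),\\
A_2(\mu,\kappa)&=\cv_z\big(\phi_2(z,\kappa)-S_2(z,\mu)\big)
\approx\kappa\big(\log(\mu/\kappa)+1\big).
\end{align*}
The branch points are continuous functions
\[
z_1(\lambda,\kappa)=\log(\kappa/\lambda)+o(1),\qquad
z_2(\mu,\kappa)=\log(\mu/\kappa)+o(1).
\]
By \eqref{cvlip} and \eqref{env}, $A_j$ is Lipschitz in $\kappa$ and
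holomorphic in its first variable, with
\begin{equation}\label{dA}
\pa_\lambda A_1=-\pa_\lambda S_1(z_1,\lambda),\qquad
\pa_\mu A_2=-\pa_\mu S_2(z_2,\mu).
\end{equation}

\medskip
\emph{Second step: $A_2-A_1$ is quasiregular in $\kappa$.} The difference
quotients of $\phi_j$ in $\kappa$ are bounded quasiregular functions of $z$,
and hence equicontinuous. Apply Rademacher's theorem at a countable dense set
of points $z$. It follows that, for almost every $\kappa$, both $\phi_j$ are
differentiable in $\kappa$, locally uniformly in $z$. Fix such a $\kappa$. By
\eqref{env} and Proposition \ref{phases} (i),
\[
\pa_\kappa A_j=(\pa_\kappa\phi_j)(z_j,\kappa)=z_j+o(1),\qquad
\pa_{\bar\kappa}A_j=(\pa_{\bar\kappa}\phi_j)(z_j,\kappa)=o(1).
\]
These functions are holomorphic in $\lambda$, respectively $\mu$, because they
are limits of bounded holomorphic functions. The first of them can therefore
be inverted, and
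\[
\pa_{\bar\kappa}A_j=K_j(\pa_\kappa A_j),
\]
where $K_j$ is holomorphic in $B(0,0.8d)$ and $K_j=o(1)$.

By surjectivity, each $z\in Z$ equals $z_1(\lambda,\kappa)$ for some
$\lambda$, and $z_2(\mu,\kappa)$ for some $\mu$. Since $\phi_1=\phi_2$ on $Z$,
we get $K_1=K_2$ at all points $(\pa_\kappa\phi_1)(z,\kappa)$, $z\in Z$. By
surjectivity again, these points fill a disc. Hence $K_1=K_2$. The derivative
of this function is $o(1)$ in $B(0,0.7d)$, and so
\[
|\pa_{\bar\kappa}(A_2-A_1)|\le o(1)\,|\pa_\kappa(A_2-A_1)|
\]
whenever $|\log(\kappa/\lambda)|$ and $|\log(\mu/\kappa)|$ are less than
$0.6d$.

Write $\mu=\lambda e^{2\zeta}$. For $|\zeta|<d/2$ and
$2R\le|\lambda|\le R^2/2$ we can now define
\[
B(\lambda,\mu)=\cv_\kappa\big(A_2(\mu,\kappa)-A_1(\lambda,\kappa)\big)
\approx2\lambda e^\zeta ,
\]
with branch point $\kappa_*(\lambda,\mu)\approx\lambda e^\zeta$. By
\eqref{env}, $B$ is holomorphic and
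\begin{equation}\label{dB}
\pa_\lambda B=-\pa_\lambda A_1(\lambda,\kappa_*),\qquad
\pa_\mu B=\pa_\mu A_2(\mu,\kappa_*).
\end{equation}

\medskip
\emph{Third step: continuation to $\lambda=\infty$.} Let $Z'$ be the disc
concentric with $Z$ of half the radius, and let $\zeta$ lie in or near $Z'$.
On $Z$ the map $S_1-S_2$ is $o(1)$-quasiregular. So
\[
B_0(\lambda,\mu)=\cv_z\big(S_1(z,\lambda)-S_2(z,\mu)\big)
=2\lambda e^\zeta+O(1/|\lambda|)
\]
is defined and holomorphic for all $|\lambda|\ge R$. Its branch point is
$z_3(\lambda,\mu)=\zeta+o(1)$. We claim that $B=B_0$ for $\zeta\in Z'$.

On $Z$ we have $\phi_2-S_2=(\phi_1-S_1)+(S_1-S_2)$. By \eqref{branch}, if two
of the points $z_1,z_2,z_3$ coincide, then all three do. In that case, by
\eqref{env} and \eqref{dA},
\[
A_2=B_0+A_1,\qquad\pa_\lambda(B_0+A_1)=0 .
\]
For given $\mu$ and $\kappa'$ with $\log(\mu/\kappa')$ in or near $Z'$,
surjectivity provides a value of the first parameter for which the points
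coincide. Therefore
\begin{equation}\label{B0}
A_2(\mu,\kappa')=\cv_{\lambda'}\big(B_0(\lambda',\mu)
+A_1(\lambda',\kappa')\big).
\end{equation}
Now fix $\lambda,\mu$, and choose $\kappa$ with
$z_1(\lambda,\kappa)=z_3(\lambda,\mu)$. For $\kappa'=\kappa$ the critical
point in \eqref{B0} is $\lambda$. We apply \eqref{second} with
$g=A_1(\cdot,\kappa')-A_1(\cdot,\kappa)$, and obtain
\[
A_2(\mu,\kappa')-A_1(\lambda,\kappa')=B_0(\lambda,\mu)+O(|\kappa'-\kappa|^2).
\]
By \eqref{branch}, $\kappa$ is the branch point $\kappa_*$. This proves the
claim.

Expand $B(\lambda,\lambda e^{2\zeta})-2\lambda e^\zeta$ in a Laurent series in
$\lambda$. The coefficients of the non-negative powers are holomorphic in
$|\zeta|<d/2$ and vanish on $Z'$. So they vanish identically. Hence $B$
extends holomorphically to all $|\lambda|\ge2R$, $|\zeta|<d/2$. The difference
$B-2\lambda e^\zeta$ is $O(1/|\lambda|)$ at infinity, and
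$B\approx2\lambda e^\zeta$ persists by the maximum principle.

\medskip
\emph{Fourth step: conclusion.} Fix $|z|<d/4$. For $|\lambda|\ge2R$ put
\[
\tilde S(\lambda)=\cv_\mu\big(S_2(z,\mu)+B(\lambda,\mu)\big)
\approx\lambda e^z,\qquad
\Theta(\lambda)=\tilde S(\lambda)-S_1(z,\lambda).
\]
The critical point is $\mu\approx\lambda e^{2z}$. By the third step $\Theta$
is holomorphic and vanishes at infinity. We claim that, for
$8R\le|\kappa|\le R^2/4$,
\begin{equation}\label{two}
\phi_1(z,\kappa)=\cv_\lambda(S_1+A_1),\qquad
\phi_2(z,\kappa)=\cv_\lambda(S_1+\Theta+A_1).
\end{equation}
For the first identity, choose $\lambda$ with $z_1(\lambda,\kappa)=z$. It is
the critical point by \eqref{dA}. For the second, choose $\mu$ with
$z_2(\mu,\kappa)=z$, and then $\lambda$ with $\kappa_*(\lambda,\mu)=\kappa$.
By \eqref{dA} and \eqref{dB} we have $\pa_\mu(S_2+B)=0$. Hence
\[
\tilde S(\lambda)=S_2+B=\phi_2(z,\kappa)-A_1,\qquad
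\tilde S'(\lambda)=\pa_\lambda B=-\pa_\lambda A_1 .
\]
This proves \eqref{two}.

Let $\mathcal M(r)=\max_{|\lambda|=r}|\Theta|$. This function is
non-increasing, and $\mathcal M(2R)=o(1)R$. By \eqref{two} and \eqref{second},
\[
|(\phi_2-\phi_1)(z,\kappa)-\Theta(\lambda)|
\le C\mathcal M(|\lambda|/2)^2/|\lambda|\qquad\text{if }z_1(\lambda,\kappa)=z .
\]
By surjectivity we can use this for each $\lambda$ with $|\lambda|=16R$, and
for each $\kappa$ with $|\kappa|=R^2/4$. The Borel--Carath\'eodory inequality
and Proposition \ref{phases} (iv) yield
\[
\mathcal M(32R)\le C\max_{|\lambda|=16R}|\re\Theta|
\le C\mathcal M(R^2/16)+CR^{-1}\mathcal M(8R)^2 .
\]
By the Schwarz lemma, $\mathcal M(R^2/16)\le512R^{-1}\mathcal M(32R)$. By the
three circles theorem, $\mathcal M(8R)^2\le\mathcal M(2R)\mathcal M(32R)$.
Thus $\mathcal M(32R)\le o(1)\mathcal M(32R)$, and $\Theta=0$.

By \eqref{two}, $\phi_1=\phi_2$ for $|z|<d/4$. The eikonal equation now gives
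$m_1=m_2$ there.
\end{proof}

We turn to Theorem \ref{T1}. Changing the unit of time, we may assume $M=1$.

\medskip
{\bf Extension of the domain.} We first show that $\rho_1=\rho_2$ at each
point $x\in\Gamma$ near which both are continuous. Suppose for instance that
$\rho_1-\rho_2\ge\delta>0$ in $X\cap B(x,2d)$. Take a smooth $h\ge0$,
$h\not\equiv0$, supported in $\Gamma\cap B(x,d)$, and use \eqref{aless} with
$h_1=h_2=h$. Let $v$ be the solution with the same trace for a constant
coefficient larger than $\rho_1$ and $\rho_2$. By the maximum principle
$v_j\ge v\ge0$. We have
$\norm h_{L^2}^2\le C\norm v_{L^2}\norm v_{W^1_2}$ and
$\norm v_{W^1_2}\le C\tau$, so that $\tau\norm v_{L^2}\ge1/C$. By the energy
estimate with an exponential weight, $v_1$ and $v_2$ are exponentially small
in $L^2(X\setminus B(x,2d))$. So \eqref{aless} does not tend to zero, contrary
to Lemma \ref{laplace}.

We push a small arc of $\Gamma$ outwards, and obtain a smooth bounded domain
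$Y\supset X$ such that $\pa X\cap Y$ is non-empty and relatively compact in
$\Gamma$. In part B) we arrange that $x_0\in Y$ and
$Y\setminus X\subset B(x_0,r_0/2)$. We extend $m_1=\rho_1/4$ to $Y\setminus X$
as a non-negative function without increasing its H\"older norm, and put
$m_2=m_1$ there. Then $\norm{m_j}_{C^\alpha}\le1$ on every disc contained in
$Y$ in part A), and on every disc contained in $Y\cap B(x_0,r_0)$ in part B).

Let $G_j$ be the inverse of $-\Delta+4\tau^2m_j$ in $Y$ with the Dirichlet
condition. For an open set $V\subset Y$ we put
\[
\ell(V)=\liminf_{\tau\to\infty}\Big(-\frac1\tau
\log\norm{1_V(G_2-G_1)1_V}_{L^2\to L^2}\Big).
\]
The resolvent identity reads
\begin{equation}\label{res}
\langle(G_2-G_1)g_1,g_2\rangle=4\tau^2\int_Y(m_1-m_2)\,G_1g_1\,G_2g_2\,dx .
\end{equation}
If $g_j$ vanishes in $X$, then $G_jg_j$ is a solution in $X$ whose trace has
compact support in $\Gamma$. So \eqref{aless} and Lemma \ref{laplace} give
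\begin{equation}\label{cap}
\ell(Y\setminus\ov X)\ge T .
\end{equation}

\medskip
{\bf The local step.} Let $\ep$ be as in Proposition \ref{local}. We show that
there is $L=L(\alpha)$ with the following property. Let $r\le1$, let the
closure of $B(y,r/\ep)$ lie in $Y$, and let $\norm{m_j}_{C^\alpha}\le1$ on
this disc. Then
\begin{equation}\label{step}
m_1=m_2\text{ in }B(y,9r),\quad\ell(B(y,4r))>Lr
\quad\Longrightarrow\quad m_1=m_2\text{ in }B(y,10r).
\end{equation}

Fix a smooth $\vartheta$ with $0\le\vartheta\le1$, $\vartheta(p)=0$ for
$p\le2$, and $\vartheta(p)=1$ for $p\ge3$. Put
$\tilde m_j=\vartheta(|x-y|/r)m_j$. Let $v_j$ solve
$\pa\db v_j=\tau^2\tilde m_jv_j$ in $Y\setminus\ov{B(y,r)}$, with $v_j=0$ on
$\pa Y$ and $v_j=h_j$ on $\pa B(y,r)$. Then
$\vartheta(|x-y|/r-1)v_j=G_jg_j$, where $g_j$ vanishes outside $B(y,4r)$ and
$\norm{g_j}_{L^2}\le C\norm{h_j}_{W^{1/2}_2}$, with $C$ independent of $\tau$.
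By Green's formula and \eqref{res}, the two Dirichlet-to-Neumann maps on
$\pa B(y,r)$ differ in norm by $o(e^{-Lr\tau})$.

We make the inversion $z=r/(x-y)$. The equations become
\[
\pa\db v_j=(r\tau)^2m_j^*v_j,\qquad m_j^*(z)=|z|^{-4}\tilde m_j(y+r/z).
\]
They hold in $\D\setminus K$, where $K\subset B(0,\ep)$ is the image of the
complement of $Y$ in the sphere, and $v_j=0$ on $\pa K$. The norms of $m_j^*$
in $C^\alpha(|z|\ge\ep)$ are bounded by an absolute constant, and $m_j^*=0$
for $|z|\ge\frac12$.

Replace the Dirichlet condition by a large constant potential on $K$. As this
constant tends to infinity, with $\tau$ fixed, the Dirichlet-to-Neumann maps
on $\pa\D$ increase to the previous ones, by the monotone convergence of
quadratic forms. The convergence is in norm. Indeed, the differences from the
map for the Laplacian are dominated by one compact operator, namely the
difference produced by a Dirichlet condition on $|z|=\frac12$. Thus
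$(m_1^*,m_2^*)$ satisfies condition $A(\ep,C,L)$ with the parameter $r\tau$,
and Proposition \ref{local} gives \eqref{step}.

\medskip
{\bf Proof of part B).} Let $y=x_0+9r\nu(x_0)$, where $\nu$ is the outward
normal. If $r\le r_1(X,x_0,r_0)$, then $B(y,9r)\subset Y\setminus\ov X$, and
the closure of $B(y,r/\ep)$ lies in $Y\cap B(x_0,r_0)$. If also
$r\le T/(2L)$, then \eqref{cap} and \eqref{step} give $m_1=m_2$ in
$B(y,10r)\supset B(x_0,r)$.

\medskip
{\bf Proof of part A).} Let $B(x,p)\subset Y$, $p\le1$, and suppose that
$m_1=m_2$ in $B(x,p)$. We claim that, for $s\ge s_0$ and $0<d\le p/2$,
\begin{equation}\label{prop}
\ell(B(x,p/2))\ge10sp\quad\Longrightarrow\quad\ell(B(x,p-d))\ge sd/2 .
\end{equation}
We use a doubly orthogonal decomposition, a device which is familiar from the
theory of separately analytic functions; compare \cite{OA,CFKU}.

Let $\mathcal H\subset L^2(B(x,p))$ be the closed subspace of solutions of the
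common equation. The restriction $G$ of $G_2-G_1$ to $L^2(B(x,p))$ is
symmetric, is bounded uniformly in $\tau$, and has its range in $\mathcal H$.
So we may regard it as an operator on $\mathcal H$. Let $I_0$ and $I_1$ be the
restrictions from $\mathcal H$ to $B(x,p/2)$ and $B(x,p-d)$. After scaling,
Proposition \ref{hopf} says that
\[
\norm{I_1u}\le a\norm{I_0u}+b\norm u,\qquad a=e^{4sp\tau},\quad
b=e^{-sd\tau/2}.
\]
Let $E$ be the spectral projection of $I_0^*I_0$ for $[b^2/a^2,\infty)$. Then
$\norm{I_1(1-E)}\le2b$ and $\norm{EGE}\le(a/b)^2\norm{I_0GI_0^*}$. Hence
\[
\norm{I_1GI_1^*}\le e^{9sp\tau}\norm{I_0GI_0^*}+4b\norm G ,
\]
which proves \eqref{prop}.

Next let $B(x,p_0)\subset Y$, $p_0\le1$, and $s\ge s_1:=\max\{s_0,L\}$.
Suppose that
\begin{equation}\label{ind}
m_1=m_2\text{ in }B(x,p_0/2),\qquad\ell(B(x,p_0/2))\ge10sp_0 .
\end{equation}
Let $p\le p_0$ be the largest radius such that $m_1=m_2$ in $B(x,p)$, and
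suppose that $p<p_0$. For small $r$ and $|y-x|=p-9r$, we have
$B(y,4r)\subset B(x,p-5r)$. So $\ell(B(y,4r))\ge5sr/2>Lr$ by \eqref{prop}. By
\eqref{step}, applied to all such $y$, we get $m_1=m_2$ in $B(x,p+r)$. This is
a contradiction. Hence $m_1=m_2$ in $B(x,p_0)$, and \eqref{prop} gives
$\ell(B(x,3p_0/4))\ge sp_0/8$. Consequently \eqref{ind} holds, with $s/80$ in
place of $s$, at every centre $x'$ with $|x'-x|\le p_0/4$.

Since $Y$ is smooth and connected, we can fix $p_0$ so small that the discs
$B(x,p_0)\subset Y$ cover $Y$, that their centres form a connected compact
set, and that one of them lies in $Y\setminus\ov X$. Every centre is reached
from this last one, through centres, by at most $n_0=n_0(Y,p_0)$ steps of
length at most $p_0/4$. If $T\ge T_0:=10\cdot80^{n_0}s_1p_0$, then \eqref{cap}
and induction give $m_1=m_2$ in $Y$. Theorem \ref{T1} is proved.
$\blacksquare$

\section{Proof of Theorem \ref{T2}}
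Changing the origin and the units, we may assume $\ov X\subset B(0,\frac12)$
and $m_j\le1$. We extend $m_j$ by zero. It suffices to prove, for large $T$,
\begin{equation}\label{goal}
|\db^{-1}(m_1-m_2)(z)|\le Ce^{-\gamma T^2}\qquad(0<|z|\le1).
\end{equation}
Indeed, this bound extends to $\C$ by continuity and the maximum principle. It
gives the bound in $W^{-1}_2$ because $m_1-m_2$ has compact support. For
bounded $T$ there is nothing to prove.

By Green's formula in $\D$, \eqref{aless} and Lemma \ref{laplace}, the pair
$(m_1,m_2)$ satisfies condition $A(0,1,T/2)$. We put $R=T/(4C_2)$, and
consider $R\le|\kappa|\le2R$. Let $N=\lfloor\gamma_0R^2\rfloor$ and $P=16N$,
where $\gamma_0$ is a small absolute constant. We omit the index $j$ for the
moment.

Let $\phi$ be any limit phase for $(m,\kappa)$. Put $g=\kappa\,\db\phi$ and
$h=\kappa^{-2}\Pi g$. Then $g$ is supported in $\ov\D$, and
\[
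\phi=\kappa z+\kappa^{-1}\db^{-1}g,\qquad\pa\phi=\kappa(1+h),\qquad
|g|\le C_0|\kappa| .
\]
Since $\Pi$ is unbounded on $L^\infty$, we cannot exclude that $\pa\phi$ is
small somewhere. We estimate the measure of $V=\{|h|>\frac12\}$, which is
finite because $h\in L^2$. Outside $V$, Lemma \ref{eik} B) gives $g=m/(1+h)$,
and so $|g|\le2$. We split $g=g1_{\C\setminus V}+g1_V$, and apply Chebyshev's
inequality in $L^P$ to the first part of $h$ and in $L^2$ to the second. This
gives
\[
|V|\le(CP/R^2)^P+CR^{-2}|V| ,\qquad\text{so that}\quad|V|\le2e^{-P}.
\]

Next we approximate $g$ by a polynomial in $\kappa^{-2}$. Define
\[
g_0=m,\qquad g_{n+1}=-\sum_{i+l=n}g_i\,\Pi g_l .
\]
These functions vanish outside $B(0,\frac12)$, which has measure less than
one. The expanded formula for $g_n$ has at most $4^n$ terms. Each of them
contains $n+1$ factors $m$ and $n$ operators $\Pi$. By H\"older's inequality,
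for $n<N$,
\[
\norm{g_n}_{L^{P/(n+1)}}\le(C_3P)^n,\qquad
\norm{\Pi g_n}_{L^{P/(n+1)}}\le(C_3P)^{n+1}.
\]
We take $\gamma_0$ so small that $\delta=C_3P/R^2\le1/(4e)$, and put
\[
g^*=\sum_{n<N}\kappa^{-2n}g_n,\qquad h^*=\kappa^{-2}\Pi g^*,\qquad
V^*=\{|h^*|>\tfrac12\}.
\]
Then $\norm{g^*}_{L^8}\le2$, and Chebyshev's inequality gives
\[
|V^*|\le\sum_{n<N}\big(2^{n+2}\delta^{n+1}\big)^{P/(n+1)}\le Ne^{-P}.
\]
The remainder
\[
r=g^*(1+h^*)-m=\sum_{\substack{i,l<N\\ i+l\ge N-1}}
\kappa^{-2(i+l+1)}g_i\,\Pi g_l
\]
satisfies $\norm r_{L^4}\le N^2e^{-N}$. Outside $V\cup V^*$ we have
$|g-g^*|\le4|h-h^*|+2|r|$. Therefore
\[
\norm{g-g^*}_{L^4}\le CR^{-2}\norm{g-g^*}_{L^4}+2N^2e^{-N}
+CR\,|V\cup V^*|^{1/8},
\]
and $\norm{g-g^*}_{L^4}\le Ce^{-N/2}$. This holds for every limit phase. The
operator $\db^{-1}$ maps $L^4(\D)$ into $L^\infty$, and we conclude
\begin{equation}\label{approx}
\big|\psi_j^\pm(z,\kappa)-\re\big(\kappa z+\kappa^{-1}\db^{-1}g_j^*(z)\big)\big|
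\le Ce^{-N/2},\qquad R\le|\kappa|\le2R .
\end{equation}

Fix $z$, and let $\Theta(\kappa)=\kappa^{-1}\db^{-1}(g_1^*-g_2^*)(z)$. This is
a polynomial in $1/\kappa$ without constant term. The coefficient of
$1/\kappa$ is $\db^{-1}(m_1-m_2)(z)$. Proposition \ref{maxp} on the disc of
radius $2R$ and \eqref{approx} give
\[
\max_{|\kappa|=R}|\re\Theta|\le\max_{|\kappa|=2R}|\re\Theta|+Ce^{-N/2}.
\]
By the Schwarz lemma for harmonic functions, the maximum on the right is at
most $\frac4\pi\arctan\frac12<1$ times the maximum on the left. Hence
$|\re\Theta|\le Ce^{-N/2}$ on $|\kappa|=R$. Taking the first Fourier
coefficient, we obtain
\[
|\db^{-1}(m_1-m_2)(z)|\le CRe^{-N/2}.
\]
Since $N$ is comparable to $T^2$, this is \eqref{goal}. Theorem \ref{T2} is
proved. $\blacksquare$

\end{document}
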